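\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{indentfirst}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\im}{Im}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\kb}{\bar\Bbbk}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\sT}{\mathsf T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\title{S-Duality on Minimal Rational Surfaces for All Simple Groups via Affine Hall-Littlewood Functions}
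\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compute the refined Vafa-Witten partition functions of the projective plane and of all Hirzebruch surfaces, for every simple group and every polarization. They are defined by counting semistable principal bundles over a finite field, and their local factors are obtained from affine Hall-Littlewood functions.

We then prove that a natural non-holomorphic completion of these functions satisfies the S-duality relation. When the group has two root lengths, the dual partition function is that of a non-split group whose relative root system is the Langlands dual one.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $W$ be the Weyl group of an affine root system and let $\lambda$ be a dominant weight. The Hall-Littlewood function of $\lambda$ is
\begin{equation}\label{def}
P_\lambda=\frac1{W_\lambda(t)}\sum_{w\in W}w(e^\lambda\Delta),\qquad \Delta=\prod_{\beta>0}\frac{1-t_\beta e^{-\beta}}{1-e^{-\beta}},
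\end{equation}
where $W_\lambda(t)$ is the Poincar\'e series of the stabilizer of $\lambda$. We let $t_\beta$ be a power of $t$ depending on the length of $\beta$, and we take the product over real roots only. Including the imaginary roots would multiply $P_\lambda$ by a series in $e^{-\delta}$.

In type $\tilde A$, Feigin and Makhlin~\cite{FM} expanded $P_\lambda$ as a sum over the integer points of a polyhedron, with weights that are products of factors $1-t^l$. Such weights suggest a count of points over a finite field. Indeed, Kapranov~\cite{Ka} had met affine Hall-Littlewood functions while counting principal bundles on surfaces. His motivation was the S-duality conjecture of Vafa and Witten~\cite{VW}, and this conjecture is our subject.

Given a surface $X$ and a simple group $G$, one forms a generating function for the moduli spaces of $G$-bundles on $X$ of each topological type. The conjecture says that these functions are modular, and that inverting the modular parameter exchanges $G$ with its Langlands dual. For rational surfaces one has to add non-holomorphic terms coming from reducible bundles. In the refined version, Euler characteristics are replaced by point counts and modular forms by Jacobi forms.

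For rational surfaces much is known in type $A$. The generating functions were computed by Yoshioka~\cite{Yo} and G\"ottsche~\cite{Go} in rank two and by Mozgovoy~\cite{Mo} and Manschot~\cite{Ma} in any rank. Their completions were studied in~\cite{VW,BM,AMP,Al}. For other groups, the effect of a blow-up is governed by~\cite{Ka} together with the correction factor found in~\cite{BFK,BKP}. Outside type $A$ we know of no computation of the partition function of $\PP^2$ and of no proof of its modularity.

We obtain both, for all simple groups, on $\PP^2$ and on all Hirzebruch surfaces. Theorem~\ref{formula} expresses the partition function as a finite sum of theta quotients multiplied by Appell-Lerch series. Theorem~\ref{main} is the S-duality relation for its completion. For groups of types $B_n$, $C_n$, $F_4$ and $G_2$ the duality takes an arithmetic form: the dual function counts bundles for the quasi-split group of type ${}^2\!A_{2n-1}$, ${}^2\!D_{n+1}$, ${}^2\!E_6$ or ${}^3\!D_4$ respectively. The same foldings occur in Vafa's physical explanation of the duality~\cite{Va}. Here the diagram automorphism is realized by the Frobenius map.

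As in~\cite{Yo,Go,Ma}, we first count bundles that are semistable along the fibres of a ruling, then move the polarization, and finally blow down. In type $A$ the local input for these steps is a count of torsion-free sheaves. We replace it by the functions $P_{k\Lambda_0}$, which count bundles on weighted blow-ups of the plane. This fact (Theorem~\ref{local}) is a geometric form of the Macdonald formula of~\cite{BKP,BGR}, and we prove the version we need by the recursion of~\cite{BKP}. Wall-crossing is organized by Arthur's truncation functions~\cite{Ar}, used as in~\cite{LR}. The completion is an average over a Gaussian truncation parameter, which extends the error functions of Zwegers~\cite{Zw} and of~\cite{ABMP}. Poisson summation then gives a lattice sum on which the duality is visible. For Appell-Lerch series of depth one such sums appear in~\cite{ES}.

We treat the refined, two-variable partition function only, and do not study its limit at $q=1$. Point-like instantons are accounted for by an explicit local factor, which is part of the definition.

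The paper has three parts. Part~\ref{part1} contains the definitions and the statements. In Part~\ref{part2} we derive the local factors from Hall-Littlewood functions. In Part~\ref{part3} we prove the two main theorems.

\part{Preliminaries and Results}\label{part1}

\section{Bundles and Partition Functions}\label{prelim}

Let $G$ be an absolutely simple adjoint group over $\Bbbk=\mathbb F_q$, not of type ${}^2\!A_{2n}$. The characteristic is assumed large compared with the rank. Fix a maximal torus $T$ in a Borel subgroup, both defined over $\Bbbk$. Let $R$ be the relative root system, with simple roots $\alpha_1,\ldots,\alpha_r$, fundamental weights $\varpi_i$, coroot lattice $Q^\vee$ and coweight lattice $\Lambda$. Thus $\Lambda$ consists of the cocharacters of $T$ defined over $\Bbbk$. Put $\fa=\Lambda\otimes\mathbb R$ and $\Omega=\Lambda/Q^\vee$. We identify $\fa$ with its dual by the invariant form for which short coroots have square 2.

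For $\alpha\in R$ let $d_\alpha$ be the dimension of the root group and put
$$\ell_\alpha=\tfrac12(\alpha^\vee,\alpha^\vee),\qquad \rho=\tfrac12\sum_{\alpha>0}d_\alpha\alpha,\qquad h_\alpha=(\rho,\alpha^\vee).$$
If $G$ is split, then $d_\alpha=1$. Otherwise $d_\alpha=\ell_\alpha$. We write $d_i,\ell_i$ for simple roots and $h^\vee$ for the dual Coxeter number of $G_{\kb}$.

The letters $L$ and $M$ denote standard Levi subgroups, and $i\in L$ means that $\alpha_i$ is a root of $L$. We have the objects $R_L^+$, $Q_L^\vee$, $\rho_L$ and the fundamental weights $\varpi^L_i$ in the span of $R_L^+$. Let $\fa_L$ be the orthogonal complement of $R_L^+$. Then $\rho^L=\rho-\rho_L$ is the projection of $\rho$ to $\fa_L$.

Our surface $X$, with canonical class $K$, is either $\PP^2$ polarized by the line $J=H$, or a Hirzebruch surface $\Sigma_a$. On $\Sigma_a$ let $f$ be the fibre and $s$ the section with $s^2=-a$, and put $J_b=s+(a+b)f$. Then
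$$J_b\cdot f=1,\qquad J_b\cdot s=b,\qquad J_b^2=a+2b,\qquad K\cdot J_b=-J_b^2-2.$$
Up to scale, the polarizations are the $J_b$ with rational $b>0$. We also allow $J_0=H$ on the blow-up $\Sigma_1$ of $\PP^2$.

An $L$-bundle $E$ has a degree (first Chern class) $\nu\in\Pic X\otimes(\Lambda/Q_L^\vee)$. The vector $\nu\cdot J\in\fa_L$ and the number $\nu^2$ are computed from the projection of $\nu$ to $\Pic X\otimes\fa_L$. For $L=G$ the degree is the 't~Hooft flux $v\in\Pic X\otimes\Omega$. The instanton number and the weight of $E$ are
$$n(E)=\frac{c_2(\fg_E)}{2h^\vee},\qquad \wt(E)=q^{\chi(\mathfrak l_E)/2}\eps^{n(E)}.$$
Here $V_E$ is the vector bundle associated with a representation $V$, and $\eps$ is a variable. The number $n(E)+\nu^2/2$ is a positive combination of the second Chern classes of the adjoint bundles of the simple factors of $L$.

Bundles with reductive structure group extend uniquely over finite subsets of a smooth surface~\cite{CS}. Hence a rational reduction of an $M$-bundle $E$ to the standard parabolic subgroup with Levi factor $L$ induces an $L$-bundle on all of $X$, its \emph{Levi bundle}. We call $E$ $J$-semistable if the degrees $\nu$ of all its Levi bundles satisfy $\varpi_i^M(\nu\cdot J)\le0$ for $i\in M\setminus L$. We use three known facts.
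\begin{enumerate}[label=(F\arabic*)]
\item Every $M$-bundle has a unique rational reduction whose Levi bundle is $J$-semistable and satisfies $\alpha_i(\nu\cdot J)>0$ for all $i\in M\setminus L$.
\item If $E$ is a $J$-semistable $L$-bundle and the connected centre of $L$ acts on $V$ by a character, then $V_E$ is slope semistable.
\item Over $\Bbbk$ there are finitely many $J$-semistable $L$-bundles with given $\nu$ and $n$.
\end{enumerate}
For ample $J$ see~\cite{Be,La,RR}. In (F2) one uses that the tangent bundle of $X$ is generically generated by global sections, so that semistable bundles are strongly semistable. For $J_0$ on $\Sigma_1$ these facts follow from the case of $\PP^2$. For $J=f$, facts (F1) and (F2) follow from Grothendieck's classification of bundles on the generic fibre.

A semistable vector bundle $\mathcal V$ with $c_1=0$ has $h^0\le\operatorname{rk}\mathcal V$ and $h^2=0$, so $c_2(\mathcal V)\ge0$ by Riemann-Roch. Together with (F2) this gives Bogomolov's inequality
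\begin{equation}\label{bog}
n(E)\ge-\nu^2/2\quad\text{for $J$-semistable }E.
\end{equation}

Suppose that a series $\mathcal F_{\Bbbk'}(\eps)$ is attached to every finite extension $\Bbbk'$ of $\Bbbk$. For a variety $X'$ we write $\mathcal F^{X'}=\prod_x\mathcal F_{\Bbbk(x)}(\eps^{\deg x})$, the product being over closed points. A series given by a formula in $G$, $L$ and $q$ is defined over $\Bbbk'$ by the same formula for $G_{\Bbbk'}$ and $L_{\Bbbk'}$. Our main example is
$$\cE_L^\pm(c)=\prod_{\alpha\in R_L^+}\prod_{j\ge1}\left(1-q^{cd_\alpha\pm h_\alpha}\eps^{j\ell_\alpha}\right)^{-1}.$$
Each factor is the zeta function of a Frobenius orbit of roots. Therefore
\begin{equation}\label{cells}
\cE_L^\pm(c)^{\mathbb A^i}=\cE_L^\pm(c+i).
\end{equation}
Now put
$$\cA_L=\frac{\cE_L^-(-1)}{\cE_L^-(0)}\prod_{i=1}^r\prod_{j\ge1}\left(1-q^{-d_i}\eps^{j\ell_i}\right)^{-1}.$$
The \emph{partition function} is
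\begin{equation}\label{Z}
Z_L^J(\nu)=\eps^{-\frac{\chi(X)}{24}\sum_i\ell_i}\,\cA_L^X\sum_E\frac{\wt(E)}{|\Aut E|},
\end{equation}
where $E$ runs over $J$-semistable $L$-bundles of degree $\nu$ and $\chi(X)$ is the topological Euler characteristic.

The factor $\cA_G$ accounts for point-like instantons. For split simply laced $G$ with fundamental degrees $D_i$ it equals $\prod_{i,j}(1-q^{-D_i}\eps^j)^{-1}$, the generating function for the intersection cohomology stalks of Uhlenbeck spaces~\cite{BFG}. For $PGL_n$ it turns the count of bundles into the usual count of torsion-free sheaves, divided by the count in rank one. Neither interpretation is used below.

\section{The Main Results}

Write $\ee(x)=e^{2\pi ix}$, $\eps=\ee(\tau)$, $q=\ee(\omega)$ and $\tau_2=\im\tau$. Let $\eta$ be Dedekind's function and put
$$\vartheta(x;\tau)=(e^{\pi ix}-e^{-\pi ix})\prod_{j\ge1}\frac{(1-\ee(x)\eps^j)(1-\ee(-x)\eps^j)}{(1-\eps^j)^2}.$$
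We need three kinds of theta functions:
$$Z_\circ=\prod_{i=1}^r\frac1{\vartheta(d_i\omega;\ell_i\tau)\,\eta(\ell_i\tau)^4},\qquad F_L=\prod_{\alpha\in R_L^+}\frac{\vartheta((h_\alpha-d_\alpha)\omega;\ell_\alpha\tau)}{\vartheta((h_\alpha+d_\alpha)\omega;\ell_\alpha\tau)},$$
$$\Theta_L(\gamma)=\sum_{\beta\in\gamma}\eps^{(\beta,\beta)/2}q^{-(\rho_L,\beta)}\qquad(\gamma\in\Lambda/Q_L^\vee).$$
In $F_L$ the vanishing numerators, which correspond to simple roots, are replaced by 1.

\begin{theorem}\label{formula}
\begin{enumerate}[label=\alph*)]
\item Let $X=\Sigma_a$, $J=J_b$ and $v=v's+v''f$. Then
$$Z_G^J(v)=Z_\circ\sum_LF_L\sum_{\substack{m\in\Lambda\cap\fa_L\\ m\equiv v'}}\eps^{a(m,m)/2}q^{(a-2)(\rho^L,m)}\prod_{i\notin L}\frac{x_i^{n_i}}{1-x_i}.$$
Here $x_i=\eps^{(m,\alpha_i^\vee)}q^{2(\rho^L,\alpha_i^\vee)}$, and $n_i$ is the least element of $-\varpi_i(v'')+\ZZ$ with $n_i\ge b\varpi_i(m)$.
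\item For any $L$, $\nu$ and $\gamma$, the function $Z_L^H(\nu)$ of $\PP^2$ is obtained from the function $Z_L^{J_0}(\nu+\gamma s)$ of $\Sigma_1$ by dividing by $\Theta_L(\gamma)/\prod_{i=1}^r\eta(\ell_i\tau)$.
\end{enumerate}
\end{theorem}

For example, take $G=PGL_2$, $X=\PP^2$ and $v\ne0$. We get Yoshioka's series
$$\frac1{\vartheta(\omega;\tau)\eta(\tau)^3\Theta_G(0)}\sum_{j\in\frac12+\ZZ}\frac{\eps^{j^2+j}q^{1-j}}{1-\eps^{2j}q^2}=\eps^{5/8}(1+O(\eps)),$$
whose leading term counts the tangent bundle.

The proof gives a similar formula for every $L$. In particular, each $Z_L^J(\nu)$ is a meromorphic function of $(\tau,\omega)$ on the product of the upper half-plane and $\mathbb C$. It depends only on the type of the group, and we regard it as such a function from now on.

For $L\subset M$ and $x,y\in\fa$, Arthur's truncation function is
$$\Gamma_L^M(x,y)=\prod_{i\in M\setminus L}\Bigl(\mathbf 1\bigl(\alpha_i(x_L)>0\bigr)-\mathbf 1\bigl(\varpi_i^M(y)>0\bigr)\Bigr),$$
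where $x_L$ is the projection of $x$ to $\fa_L$. Let $Y$ be the Gaussian random vector in $\fa$ with
$$\text{mean }\ -(K\cdot J)\,\frac{\im\omega}{\tau_2}\,\rho\qquad\text{and covariance }\ \frac{J^2}{4\pi\tau_2}\cdot\mathrm{Id}.$$
The \emph{completed partition function} is
\begin{equation}\label{hat}
\widehat Z_G(v;\tau,\omega)=\sum_L\sum_{\nu\mapsto v}Z_L^J(\nu)\,q^{(\rho^L,\nu\cdot K)}\,\EE\,\Gamma_L^G(\nu\cdot J,\nu\cdot J+Y).
\end{equation}
The term $L=G$ is $Z_G^J(v)$. The other terms come from reducible bundles, and their coefficients are Gaussian measures of cones. In rank one these are values of the error function.

Let $G$ be split and put $\ell=\max\ell_\alpha$. If $\ell=1$, let $G^\dagger=G$. Otherwise let $G^\dagger$ be the non-split adjoint group with relative root system $R^\vee$:
$$B_n^\dagger={}^2\!A_{2n-1},\qquad C_n^\dagger={}^2\!D_{n+1},\qquad F_4^\dagger={}^2\!E_6,\qquad G_2^\dagger={}^3\!D_4.$$
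The group $\Omega^\dagger$ of $G^\dagger$ is dual to $\Omega$. With the intersection form, this gives a pairing $v\cdot v^\dagger\in\mathbb Q/\ZZ$ between the fluxes of $G$ and of $G^\dagger$.

\begin{theorem}\label{main}
Let $G$ be split and let $X$ be $\PP^2$ or a Hirzebruch surface with any polarization. The series~\eqref{hat} converges and
$$\widehat Z_G\Bigl(v;-\frac1{\ell\tau},\frac\omega\tau\Bigr)=\frac{(-1)^r}{|\Omega|^{b_2(X)/2}}\,\ee\Bigl(-\frac{\iota\omega^2}\tau\Bigr)\sum_{v^\dagger}\ee(v\cdot v^\dagger)\,\widehat Z_{G^\dagger}(v^\dagger;\tau,\omega),$$
where $\iota=\frac\ell2\bigl(K^2|\rho|^2+\sum_i\ell_i^{-1}\bigr)$. Moreover, for $G$ and for $G^\dagger$ the shift $\tau\mapsto\tau+1$ multiplies $\widehat Z(v)$ by $\ee\bigl(-\frac{v^2}2-\frac{\chi(X)}{24}\sum_i\ell_i\bigr)$.
\end{theorem}

Here $v^2/2\in\mathbb Q/\ZZ$ is computed from any lift of $v$ to $\Pic X\otimes\Lambda$.

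{\bf Remark.} For simply laced $G$, the functions $\widehat Z_G(v)$ thus transform as a vector-valued Jacobi form of weight 0, with the matrix predicted in~\cite{VW}. The case $v=0$ exchanges the theory of the simply connected group with the sum over all fluxes, which is the theory of the adjoint group.

\part{Local Tools: Hall-Littlewood Functions and Modifications of Bundles}\label{part2}

\section{Identities for Hall-Littlewood Functions}

We use the affine root system with real roots $\beta=\alpha^\vee+j\ell_\alpha\delta$ and parameters $t_\beta=t^{d_\alpha}$. Its simple roots are $\beta_i=\alpha_i^\vee$ and $\beta_0=\delta-\theta^\vee$, where $\theta$ is the highest root of $R$ and $d_0=1$. Weights are written as $\mu=k\Lambda_0+\bar\mu+j\delta$. The simple reflections are $s_i\mu=\mu-\mu_i\beta_i$, with $\mu_i=\alpha_i(\bar\mu)$ and $\mu_0=k-\theta(\bar\mu)$. We put $t=q^{-1}$ and $\eps=e^{-\delta}$. In this section $t$ is a variable and everything is expanded in the ring $\mathcal R=\ZZ[[t,e^{-\beta_0},\ldots,e^{-\beta_r}]]$.

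Let $\ct$ denote the part of a series supported on $\ZZ\delta$. Put $\Psi=\sum_{\beta\in Q^\vee}e^\beta\eps^{(\beta,\beta)/2}$ and $\cE^\pm=\cE_G^\pm$. Cherednik's constant term and Macdonald-Mehta identities~\cite{Ch} and Macdonald's identity~\cite{M2} state, respectively, that
\begin{equation}\label{known}
\ct(\Delta^{-1})=\frac{\cE^-(-1)\cE^-(1)}{\cE^-(0)^2},\qquad \ct(\Psi\Delta^{-1})=\frac{\cE^-(-1)}{\cE^-(0)},\qquad P_0=\frac1{\ct(\Delta^{-1})}.
\end{equation}
We set $S_\lambda=\ct(\Delta^{-1})P_\lambda$.

\begin{proposition}\label{values}
\begin{enumerate}[label=\alph*)]
\item $S_{\Lambda_0}=e^{\Lambda_0}\Psi\,\cE^-(1)/\cE^-(0)$.
\item Modulo $\eps^k$, the substitution $e^\beta\mapsto t^{(\rho,\beta)}$, $\beta\in Q^\vee$, takes $e^{-k\Lambda_0}S_{k\Lambda_0}$ to
$$\frac{\cE^+(0)\,\cE^-(1)}{\cE^+(-1)\,\cE^-(0)}.$$
\end{enumerate}
\end{proposition}
\begin{proof}
a) We follow~\cite{Vi}. The quotient $w(\Delta)/\Delta$ is a power series in the $e^{-\beta}$ with $\beta>0$ and $w^{-1}\beta<0$. Suppose that $w\lambda-\sum c_\beta\beta=\lambda-j\delta$ for such roots. Applying $w^{-1}$ shows that $w\lambda=\lambda$ and that all $c_\beta$ vanish. Hence $\ct(e^{-\lambda}P_\lambda\Delta^{-1})=1$. The series $P_{\Lambda_0}$ is $W$-invariant, and $W$ is transitive on $\Lambda_0+Q^\vee$ modulo $\delta$. So $P_{\Lambda_0}$ is $e^{\Lambda_0}\Psi$ times a series in $\eps$, which must be $1/\ct(\Psi\Delta^{-1})$. Now apply~\eqref{known}.

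b) Modulo $\eps^k$ only the finite Weyl group contributes to~\eqref{def}. Summing over it gives
$$e^{-k\Lambda_0}P_{k\Lambda_0}\equiv\prod_{\alpha\in R}\prod_{j\ge1}\frac{1-t^{d_\alpha}e^{-\alpha^\vee}\eps^{j\ell_\alpha}}{1-e^{-\alpha^\vee}\eps^{j\ell_\alpha}}.$$
This specializes to $\cE^+(0)\cE^-(0)/(\cE^+(-1)\cE^-(-1))$, and we multiply by $\ct(\Delta^{-1})$.
\end{proof}

The Demazure-Lusztig operators are
$$\sT_i=t^{d_i}+c_i(s_i-1),\qquad c_i=\frac{t^{d_i}-e^{-\beta_i}}{1-e^{-\beta_i}}.$$
They satisfy the braid relations and $(\sT_i-t^{d_i})(\sT_i+1)=0$, so they define operators $\sT_w$. For $\mu_i=0$ we have $\sT_ie^\mu=t^{d_i}e^\mu$. For $\mu_i>0$ we have
\begin{equation}\label{DL}
\sT_ie^\mu=(1-t^{d_i})\left(e^{\mu-\beta_i}+\ldots+e^{s_i\mu+\beta_i}\right)+e^{s_i\mu}.
\end{equation}
The next identity is due to Cherednik and Ma~\cite{CM}; see also~\cite{BKP}.

\begin{proposition}\label{symm}
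For dominant $\lambda$ we have $\sum_{w\in W}\sT_we^\lambda=W_\lambda(t)S_\lambda$ in $e^\lambda\mathcal R$.
\end{proposition}
\begin{proof}
Expand $\sT_w$ along a reduced word as a combination of elements $x\in W$. At the letter $i$, the current element $x$ either moves to $xs_i$ with the factor $x(c_i)$, or stays with the factor $x(t^{d_i}-c_i)$. Both factors lie in $\mathcal R$. If $x\beta_i>0$, they lie in the ideal generated by $t$ and the $e^{-\beta_j}$.

The moves with $x\beta_i<0$ decrease the length, so they do not outnumber the steps with $x\beta_i>0$. A run of stays with $x\beta_i<0$ is a reduced word in a finite parabolic subgroup, so its length is bounded. Thus the number of steps with $x\beta_i>0$ grows linearly with the length of $w$. It follows that $\sum_w\sT_w=\sum_xC_x\,x$ converges, with $C_x\in\mathcal R$.

This sum is annihilated by right multiplication by $\sT_i-t^{d_i}$. This gives $C_x\,x(c_i)=C_{xs_i}\,xs_i(c_i)$, which means that $C_x/x(\Delta)$ does not depend on $x$. Applying the sum to $1$ shows that the common value is $1/P_0$, and~\eqref{known} finishes the proof.
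\end{proof}

\section{Bundles on a Weighted Blow-Up}\label{blow}

In this section $G$ is replaced by its simply connected cover, and $\lambda=k\Lambda_0$ with $k\ge1$.

Let $\pi:X_k\to\Spec\Bbbk[z,y]$ be the blow-up of the ideal $(z^k,y)$ and put $u=z^k/y$. The surface $X_k$ is covered by the charts $\Spec\Bbbk[z,u^{-1}]$ and $\Spec\Bbbk[z,y,u]/(uy-z^k)$. The exceptional curve $C$ is a projective line with coordinate $u$. It meets the proper transform $D$ of $\{y=0\}$ at $u=\infty$.

Let $\mathcal X_k$ be the set of $G$-bundles on $X_k$ trivialized off $C$. Such a bundle $E$ is determined by a point $\phi\in\Gr(\Bbbk(u))$, where $\Gr$ is the affine Grassmannian in the variable $z$. We also view $\phi$ as a map $\PP^1\to\Gr$. Define
\begin{equation}\label{chi}
\chi(\phi)=\len\left(\fg[z,y]/\pi_*\fg_E\right)+\len R^1\pi_*\fg_E,\qquad n(\phi)=\frac{\chi(\phi)}{2h^\vee}.
\end{equation}
The point $\phi(\infty)$ lies in the orbit of a unique $z^{\bar\mu}$ under the loop group of the negative maximal unipotent subgroup. Put
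$$\mu(\phi)=\lambda+\bar\mu-n(\phi)\delta,\qquad|\lambda-\mu(\phi)|=h^\vee n(\phi)-(\rho,\bar\mu).$$
The linear function $|\cdot|$ defined in this way takes the value $d_i$ on $\beta_i$.

\begin{theorem}\label{local}
$\displaystyle\sum_{\phi\in\mathcal X_k}t^{|\lambda-\mu(\phi)|}e^{\mu(\phi)}=S_\lambda$, each coefficient on the left being a finite sum.
\end{theorem}

For $G=SL_n$ the formula of~\cite{FM} is therefore a polyhedral expression for this count, up to a series in $\eps$.

All constructions in the proof are canonical. We carry them out over $\kb$, using the absolute roots, and count the Frobenius-fixed points at the end. An affine root of $G_{\kb}$ corresponds to a subgroup $\{x_\alpha(cu^j)\}$ of $G[u^{\pm1}]$, and its value on $\mu$ is $\alpha(\bar\mu)+jk$. Let $B^-\subset G[u^{\pm1}]$ be the negative Iwahori subgroup, consisting of the loops that are regular at $u=\infty$ with value in the negative Borel subgroup.

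In the ring $\kb[u^{\pm1}]((z))$, let $A_-$ consist of the series in monomials $u^jz^c$ with $j\le0$, and let $A_+$ consist of those with $jk+c\ge0$. These rings are obtained by completing the two charts along $C$ and removing $C$. Put $\mathbf K=G(\kb[u^{\pm1}][[z]])$. For a proper subset $I$ of the simple affine roots, let $\mathcal P_I\subset G(\kb((z))((u^{-1})))$ be the negative parahoric subgroup and $M_I\subset G[u^{\pm1}]$ its Levi factor. Put $\mathbf P_I=\mathcal P_I\cap G(A_-[u])$.

Bundles on the affine line are trivial, so $E$ is trivial on both completed charts. Using also the Iwasawa decomposition at $u=\infty$, we can write
$$\phi=g_+\mathbf K=p\mathbf K,\qquad g_+\in G(A_+),\quad p\in\mathbf P_\emptyset.$$
The toric part of $p$ has valuation $\bar\mu$. Let $\bar g\in G[u^{\pm1}]$ be the reduction of $g=g_+^{-1}p\in\mathbf K$ modulo $z$. Its class in $G[u]\backslash G[u^{\pm1}]/B^-$ depends only on $\phi$. If this class is represented by $w$ in the Birkhoff decomposition, we put $\kappa(\phi)=w^{-1}\lambda$. For $\phi$ defined over $\Bbbk$ this weight lies in $W\lambda$. Let $\Xi_\kappa$ be the part of the sum in Theorem~\ref{local} with $\kappa(\phi)=\kappa$.

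\begin{proposition}\label{base}
If $\kappa(\phi)=\lambda$, then $\phi=1$. Hence $\Xi_\lambda=e^\lambda$.
\end{proposition}
\begin{proof}
We have $\bar g\in G[u]B^-$, and $\fg[u^{\pm1}]=\fg[u]+\operatorname{Lie}B^-$. By successive approximation in $z$ we get $g=g'g''$ with $g'\in G(\kb[u][[z]])$ and $g''\in\mathbf P_\emptyset\cap\mathbf K$. The element $g_+g'=p(g'')^{-1}$ represents $\phi$. It lies in $G(A_+\cap A_-)=G(\kb[[z,y]])\subset\mathbf K$.
\end{proof}

Let $\fg_E^I$ be the reflexive sheaf on $X_k$ that equals $\fg_E$ off $D$ and is given by the lattice $\operatorname{Lie}\mathcal P_I$ along $D$. Define a sheaf $\fg^I$ on the plane in the same way. Let $\chi_I(\phi)$ be given by~\eqref{chi} for this pair of sheaves.

\begin{proposition}\label{euler}
$\chi_I(\phi)-2|\lambda-\mu(\phi)|$ is the sum of the values on $\mu(\phi)$ of the positive roots of $M_I$.
\end{proposition}
\begin{proof}
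The sheaves $\fg_E^I/\fg_E^\emptyset$ and $\fg^I/\fg^\emptyset$ live on the line with coordinate $z$. They are lattices in the span of the positive root vectors $e_\alpha u^j$ of $M_I$, and $\chi_I-\chi_\emptyset$ is their relative index. The second lattice is spanned by the vectors $e_\alpha y^{-j}=z^{-jk}e_\alpha u^j$. After completion, the first is the image under $p$ of the lattice spanned by the $e_\alpha u^j$. Since $p$ acts triangularly, the index is $\sum(\alpha(\bar\mu)+jk)$.

For the set $I$ of finite simple roots we have $\chi_I=\chi$, and this sum is $2(\rho,\bar\mu)$. Hence $\chi_\emptyset=2|\lambda-\mu|$.
\end{proof}

\begin{proposition}\label{step}
If $\kappa_i>0$ and the sum $\Xi_\kappa$ has finitely many terms, then so does $\Xi_{s_i\kappa}$, and $\Xi_{s_i\kappa}=\sT_i\Xi_\kappa$.
\end{proposition}
\begin{proof}
Let $I$ be the Frobenius orbit of simple affine roots corresponding to $i$. It consists of $d=d_i$ orthogonal roots. The relevant building is thus the tree of $SL_2$ over $\mathbb F_{q^d}((z))$. It has a distinguished end, fixed by the negative Borel subgroup.

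Write $\phi=p\mathbf K$, now allowing any $p\in\mathbf P_I$. The image of $p$ in $M_I(\kb((z)))$ defines a vertex of the tree that depends only on $\phi$. Suppose that $\kappa(\phi)\in\{\kappa,s_i\kappa\}$. The double cosets of the points $\bar ge$, for $e\in M_I/(M_I\cap B^-)=(\PP^1)^I$, divide $(\PP^1)^I$ into the orbits of a Borel subgroup of $M_I$. The unique closed orbit is a point, and it defines a marked edge at our vertex. This edge also depends only on $\phi$. Taking $p\in\mathbf P_\emptyset$, we see that $\kappa(\phi)=s_i\kappa$ if the marked edge points toward the end, and $\kappa(\phi)=\kappa$ otherwise.

Embed $SL_2(\mathbb F_{q^d}[z])$ in $G(\Bbbk[z,y^{\pm1}])$ by the root subgroups of $\pm I$, with $u$ replaced by $y^{-1}$. This group lies in $G(A_+)\cap\mathbf P_I$, so it acts on $\mathcal X_k$ without changing $g$. The marked vertex is therefore equivariant. The orbits are finite, because a congruence subgroup fixes any given $\phi$. The group preserves $\fg^I$ and hence $\chi_I$. By Proposition~\ref{euler}, the weights $\mu(\phi)$ in one orbit lie in one $\beta_i$-string. Finally, the group fixes a vertex $o$, and $\mu(\phi)_i$ is the horocyclic coordinate of the vertex of $\phi$, measured from $o$ toward the end.

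Take an orbit whose vertices lie at distance $j$ from $o$. Let $\mu$ be the weight in its string with $\mu_i=j$, and put $\bar q=q^d$. The numbers of vertices with coordinates $j,\ j-2,\ j-4,\ \ldots,\ -j$ are
$$1,\ \ \bar q-1,\ \ (\bar q-1)\bar q,\ \ \ldots,\ \ (\bar q-1)\bar q^{\,j-2},\ \ \bar q^{\,j}.$$
Except at the first of these vertices, the edge toward the end is the edge toward $o$. By~\eqref{DL}, the contributions of the orbit to $(\Xi_\kappa,\Xi_{s_i\kappa})$ are proportional to
$$\begin{cases}
(e^\mu,\ \sT_ie^\mu)&\text{if $j>0$ and the marked edge points toward $o$},\\
((\bar q-1)e^\mu+\bar q\,\sT_ie^\mu,\ e^\mu)&\text{if $j>0$ and it does not},\\
(\bar q\,e^\mu,\ e^\mu)&\text{if $j=0$}.
\end{cases}$$
In each case $\sT_i$ takes the first entry to the second. Every orbit contributes to $\Xi_\kappa$, which gives the finiteness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}.]
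By Propositions~\ref{base} and~\ref{step}, $\Xi_{w\lambda}=\sT_we^\lambda$ whenever $w$ is minimal in $wW_\lambda$. By Proposition~\ref{symm}, the sum of these expressions converges to $S_\lambda$ in $e^\lambda\mathcal R$.

The coefficient of $e^\mu$ in $\Xi_\kappa$ is a polynomial in $t$. After multiplication by $q^{|\lambda-\mu|}$ it is an integer for infinitely many $q$, so its degree is at most $|\lambda-\mu|$. Convergence now forces it to vanish for all but finitely many $\kappa$.
\end{proof}

\section{The Three Local Factors}

We return to the adjoint group and its Levi subgroups. If an $L$-bundle is modified along an exceptional curve or along a fibre, its weight is multiplied by a factor that depends only on the modification. By Lang's theorem, bundles are trivial on formal discs, so the modifications can be described by points of the affine Grassmannian $\Gr_L$.

Fix a bundle on a surface and blow up a rational point. The bundles on the blow-up that agree with the given one off the exceptional curve $s$ correspond to the points of $\Gr_L(\Bbbk(u))$. Let $B_L(\gamma)$ be the sum of the weight factors of those that change the degree by $\gamma s$.

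Similarly, the points $\phi\in\Gr_L(\Bbbk(u))$ with $\phi(0)=1$ correspond to the modifications of the trivial bundle on $\PP^1_u\times\mathbb A^1_z$ along $z=0$ that do not change it along the section $u=0$. Let $V_L$ be the sum of their weight factors.

\begin{proposition}\label{BV}
$\displaystyle B_L(0)=\frac{\cE_L^-(1)}{\cE_L^-(0)}\,\Theta_L(0)$ \ and \ $\displaystyle V_L=\frac{\cE_L^+(0)\,\cE_L^-(1)}{\cE_L^+(-1)\,\cE_L^-(0)}$.
\end{proposition}
\begin{proof}
Only the neutral component of $\Gr_L$ is involved, so both series are products over the simple factors of the simply connected cover of the derived group of $L$. Passing to a factor rescales the exponent of $\eps$ by the ratio of the invariant forms. If the factor is a Weil restriction of degree $d$, it also replaces $q$ by $q^d$. The right-hand sides behave in the same way. So we may assume that $L$ is the group $G$ of Section~\ref{blow}.

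The substitution $e^\beta\mapsto t^{(\rho,\beta)}$ turns $t^{|\lambda-\mu(\phi)|}e^{\mu(\phi)-\lambda}$ into $q^{-\chi(\phi)/2}\eps^{n(\phi)}$. For $k=1$ this is the weight factor of $\phi$, by the Leray spectral sequence. The first formula follows from Theorem~\ref{local} and Proposition~\ref{values}a).

For $\phi$ with $\phi(0)=1$, let $\chi'(\phi)$ be defined as in~\eqref{chi}, using the projection $\PP^1\times\mathbb A^1\to\mathbb A^1$. The weight factor of $\phi$ is $q^{-\chi'/2}\eps^{\chi'/2h^\vee}$. By Proposition~\ref{values}b) it suffices to show the following. For fixed $c$ and large $k$, the sets
$$\{\phi\in\mathcal X_k:\chi(\phi)\le c\}\quad\text{and}\quad\{\phi:\phi(0)=1,\ \chi'(\phi)\le c\}$$
coincide, and $\chi=\chi'$ on them.

For $\phi$ in either set, the adjoint lattice $\mathcal L_\phi$ contains $z^c\fg$. It is self-dual for the Killing form, so $z^c\fg[[z]]\subset\mathcal L_\phi\subset z^{-c}\fg[[z]]$. Take $k>2c$ and consider series whose pole in $z$ has order at most $c$. Modulo $z^k$, such a series lies in $A_+$ exactly when it is regular at $u=0$ and its value there has no pole in $z$.

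Applying this to the matrices $\operatorname{Ad}(g_+^{\pm1})$, we see that $\phi(0)=1$ for $\phi$ in the first set. Conversely, if $\phi(0)=1$, then near $u=0$ the map $\phi$ lies in the big cell. It is then represented by a polynomial in $z^{-1}$ that is congruent to 1 modulo $u$ and whose degree is bounded in terms of $c$. Since $uz^{-j}=z^{k-j}/y$, for large $k$ this polynomial is regular off $C$ near the point $u=0$ of $X_k$. Hence $\phi\in\mathcal X_k$.

Finally, consider the quotient of $\fg_E$ by the sections of the trivial bundle that vanish to order $c$ along $z=0$ at its generic point. Both $\chi$ and $\chi'$ equal the amount by which the Euler characteristic of this quotient drops when the trivial bundle is replaced by $E$. The two surfaces agree near $C\setminus\{u=0\}$. On the chart around $u=0$ the two quotients have the same sections, by the above description of $A_+$ and because $\phi(0)=1$. So $\chi=\chi'$.
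\end{proof}

The third factor counts the singularities of a rational reduction. Let $L\subset M$ and let $U$ be the unipotent radical of the corresponding parabolic subgroup of $M$. It has a central filtration whose quotients $\mathfrak u_1,\mathfrak u_2,\ldots$ are representations of $L$.

Consider $U$-torsors on the punctured formal neighbourhood of a point on a surface. Such a torsor is built by choosing successive lifts along the filtration. We give it a multiplicity, equal to the number of sequences of isomorphism classes of lifts that lead to it. The trivial torsor has multiplicity 1.

The induced $M$-bundle $E$ extends over the puncture. For a representation $V$ of $M$, choose a filtration stable under the parabolic subgroup, with $U$ acting trivially on the quotients. It induces a filtration of $V_E$ with torsion-free quotients. Let $c_V$ be their total colength in their double duals. If $c_\fg=0$, then the reduction extends and the torsor is trivial. Define $\cC_{L,M}$ as the sum of $q^{-c_{\mathfrak m}/2}\eps^{c_\fg/2h^\vee}$ over all torsors, counted with multiplicity.

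\begin{lemma}\label{factor}
Let $E_L$ be an $L$-bundle of degree $\nu$ on $X$ with $H^2(X,(\mathfrak u_j)_{E_L})=0$ for all $j$. Consider $M$-bundles $E$ equipped with a rational reduction and an identification of its Levi bundle with $E_L$. The sum of $\wt(E)$ over such triples, each divided by its number of automorphisms, is
$$\wt(E_L)\,q^{(\rho_M-\rho_L,\,\nu\cdot K)}\,\cC_{L,M}^X.$$
\end{lemma}
\begin{proof}
A triple is a torsor under the twist of $U$ by $E_L$, defined on the complement $X^\circ$ of some finite set. Fix this set. For $\mathcal V=(\mathfrak u_j)_{E_L}$ we have $H^0(X^\circ,\mathcal V)=H^0(X,\mathcal V)$, $H^2(X^\circ,\mathcal V)=0$ and an exact sequence
$$0\to H^1(X,\mathcal V)\to H^1(X^\circ,\mathcal V)\to\bigoplus_{x\notin X^\circ}H^2_x(\mathcal V)\to0.$$
Here $H_x^2(\mathcal V)$ is the first cohomology of the punctured formal neighbourhood of $x$. So at the $j$-th step of the filtration, every collection of local lifts comes from global lifts. Their number, counted with automorphisms, is $q^{-\chi(\mathcal V)}$.

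By induction on $j$, the number of global torsors with prescribed local classes is $q^{-\chi(\mathfrak u_{E_L})}$ times the product of the local multiplicities. Next, $\chi(V_E)=\chi(V_{E_L})-\sum_xc_V$. Let $\mathfrak u^-$ be the opposite nilradical. Then $\mathfrak m=\mathfrak l\oplus\mathfrak u\oplus\mathfrak u^-$, and Riemann-Roch gives
$$\tfrac12\left(\chi(\mathfrak u^-_{E_L})-\chi(\mathfrak u_{E_L})\right)=(\rho_M-\rho_L,\,\nu\cdot K).$$
It remains to let the finite set grow.
\end{proof}

\begin{proposition}\label{C}
$\displaystyle\cC_{L,M}^X=(\cA_L/\cA_M)^X$ \ and \ $\displaystyle B_L(\gamma)=\frac{\cE_L^-(1)}{\cE_L^-(0)}\,\Theta_L(\gamma)$.
\end{proposition}
\begin{proof}
Write $\cC_L=\cC_{T,L}$. Consider $L$-bundles on $\PP^2$ with a rational Borel reduction whose Levi bundle is trivial. These bundles are semistable, and each has finitely many such reductions. So by (F3) and Lemma~\ref{factor} the coefficients of $\cC_L$ are finite.

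Now count $L$-bundles on $\Sigma_1$ of degree $\gamma s$, together with a rational Borel reduction whose degree is a multiple of $s$. We have $H^2(\Sigma_1,\mathcal O(js))=0$ for all $j$, so Lemma~\ref{factor} applies. On the other hand, such a pair is a pair on $\PP^2$ as above together with a modification along $s$. Comparing the two counts gives $\cC_L^{\Sigma_1}\Theta_L(\gamma)=\cC_L^{\PP^2}B_L(\gamma)$, that is,
$$B_L(\gamma)=\cC_L^{\mathbb A^1}\,\Theta_L(\gamma).$$
For $\gamma=0$, Proposition~\ref{BV} yields $\cC_L^{\mathbb A^1}=\cE_L^-(1)/\cE_L^-(0)$. This proves the second formula. It holds over every finite extension of $\Bbbk$. By~\eqref{cells} and induction on the order in $\eps$, we get $\cC_L=\cE_L^-(0)/\cE_L^-(-1)$.

Finally, count $M$-bundles on $X$ with a rational Borel reduction whose Levi bundle is trivial. We may do this directly, or by first constructing the intermediate $L$-bundle. Lemma~\ref{factor} applies in both cases, because the relevant sheaves are filtered by ideal sheaves of finite subschemes. This gives $\cC_M^X=\cC_{L,M}^X\cC_L^X$, which is the first formula.
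\end{proof}

\part{Proofs of the Main Theorems}\label{part3}

\section{Wall-Crossing and Proof of Theorem~\ref{formula}}

Part b) of Theorem~\ref{formula} is now immediate. Semistability with respect to $H$ is not affected by modifications along $s$. So passing from $\PP^2$ to $\Sigma_1$ multiplies~\eqref{Z} by
$$\eps^{-\sum_i\ell_i/24}\cA_L^{\mathbb A^1}B_L(\gamma)=\Theta_L(\gamma)\Big/\prod_i\eta(\ell_i\tau).$$

For part a) let $X=\Sigma_a$. We first evaluate~\eqref{Z} for $J=f$.

\begin{proposition}\label{fibre}
Let $\nu=ms+m'f$. If $m$ is represented by an element of $\Lambda\cap\fa_L$, then $Z_L^f(\nu)=\eps^{-\nu^2/2}Z_\circ F_L$. Otherwise $Z_L^f(\nu)=0$. Inequality~\eqref{bog} holds for $J=f$.
\end{proposition}
\begin{proof}
A bundle on the projective line is semistable exactly when it is induced from a central cocharacter. This gives the condition on $m$. Twisting by $\mathcal O(s)^{-m}$, we may assume that $m=0$.

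On the generic fibre, $E$ is then canonically the pullback of $E|_s$. Hence $E$ is obtained from this pullback by modifications along finitely many fibres, of the kind counted by $V_L$. This proves~\eqref{bog}. It also shows that the sum in~\eqref{Z} equals $V_L^{\PP^1}$ times
$$q^{\dim L/2}\sum_{E'}\frac1{|\Aut E'|}=\prod_{i=1}^r\frac1{[d_i]}\prod_{\alpha\in R_L^+}\frac{[h_\alpha-d_\alpha]}{[h_\alpha+d_\alpha]}.$$
Here $E'$ runs over $L$-bundles of degree $m'$ on $\PP^1$, $[c]=q^{c/2}-q^{-c/2}$, and $[0]$ is read as 1. This equality is Siegel's formula for $\PP^1$. It follows from the Birkhoff decomposition and from Macdonald's formulas for the Poincar\'e series of the finite and affine Weyl groups~\cite{M1}.

The surface $X$ has cells of dimensions $0,1,1,2$. By~\eqref{cells} and Proposition~\ref{BV},
$$V_L^{\PP^1}\left(\frac{\cE_L^-(-1)}{\cE_L^-(0)}\right)^X=\frac{\cE_L^+(1)\,\cE_L^-(-1)}{\cE_L^+(-1)\,\cE_L^-(1)}.$$
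This completes the product over $R_L^+$ to $F_L$. The remaining factors of $\cA_L^X$ and the power of $\eps$ in~\eqref{Z} complete $\prod_i[d_i]^{-1}$ to $Z_\circ$.
\end{proof}

Expanding the product that defines $\Gamma$, we get
\begin{equation}\label{expand}
\Gamma_L^M(x,y)=\sum_{L\subset L'\subset M}\ \prod_{i\in L'\setminus L}\mathbf 1(\alpha_i(x_L)>0)\prod_{i\in M\setminus L'}\bigl(-\mathbf 1(\varpi_i^M(y)>0)\bigr).
\end{equation}
Part b) of the next lemma is a form of Langlands' combinatorial lemma.

\begin{lemma}\label{gamma}
\begin{enumerate}[label=\alph*)]
\item Let $x,y\in\fa_L$ be orthogonal to $\fa_M$. If $\Gamma_L^M(x,y)\ne0$, then $(x,y)\le0$.
\item The matrices $\Gamma=(\Gamma_L^M)$ satisfy $\Gamma(x,x)=1$ and $\Gamma(x,y)\Gamma(y,y')=\Gamma(x,y')$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $(x,y)=\sum_{i\in M\setminus L}\ell_i\,\alpha_i(x)\varpi_i^M(y)$. If $\Gamma_L^M(x,y)\neq0$, no summand is positive. This proves a).

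For $L\ne M$, part a) shows that $\Gamma_L^M(x,x)$ can be nonzero only if the relevant projection of $x$ is zero. In that case it vanishes as well. So $\Gamma(x,x)=1$. By~\eqref{expand}, $\Gamma(x,y)$ is a matrix depending on $x$ times a matrix depending on $y$. These two matrices are inverse to each other when $x=y$, and b) follows.
\end{proof}

\begin{proposition}\label{wall}
For $J=f$, $J'=J_b$ and any $M$ we have
\begin{equation}\label{wc}
Z_M^{J'}(\nu)=\sum_{L\subset M}\sum_{\nu'\mapsto\nu}\Gamma_L^M(\nu'\cdot J,\nu'\cdot J')\,q^{(\rho_M-\rho_L,\,\nu'\cdot K)}Z_L^J(\nu').
\end{equation}
\end{proposition}
\begin{proof}
Let $J$ be $f$ or an ample class $J_{b_1}$, and let $J'=J_{b_2}\ne J$.

\emph{Step 1.} Fix an $M$-bundle $E$. It has finitely many rational reductions, say with Levi factor $L'$ and degree $\nu'$, such that $\varpi_i^M(\nu'\cdot J')>0$ for all $i\in M\setminus L'$. Indeed, such a reduction is determined by line subsheaves of positive degree in fixed vector bundles. (For $J'=H$ we work on $\PP^2$.) Count these reductions with the signs $(-1)^{|M\setminus L'|}$, and refine each of them by the reduction of its Levi bundle given by (F1) for $J$. By~\eqref{expand}, the signed count equals
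\begin{equation}\label{point}
\sum\Gamma_L^M(\nu'\cdot J,\nu'\cdot J'),
\end{equation}
the sum being over all rational reductions of $E$ with $J$-semistable Levi bundle. The signed count does not depend on $J$. Computing it with $J=J'$, we see from Lemma~\ref{gamma} that~\eqref{point} is 1 if $E$ is $J'$-semistable and 0 otherwise.

\emph{Step 2.} Let $\nu''$ be the component of $\nu'$ orthogonal to $\fa_M$. Since $\Pic X$ has rank two,
$$-\bigl((J\cdot J')^2-J^2J'^2\bigr)\nu''^2=J'^2|\nu''\cdot J|^2+J^2|\nu''\cdot J'|^2-2(J\cdot J')(\nu''\cdot J,\nu''\cdot J').$$
For a nonzero term of~\eqref{point}, all three summands on the right are nonnegative by Lemma~\ref{gamma}. The coefficient in brackets on the left is 1 for $J=f$ and $(b_1-b_2)^2$ otherwise.

Fix $n_0$ and disregard all terms with $n(E)+\nu^2/2>n_0$. The instanton number of a Levi bundle does not exceed $n(E)$, so~\eqref{bog} gives $0\le-\nu''^2\le2n_0$. Hence
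$$|\nu''\cdot f|^2\le\frac{2n_0}{a+2b_2}\quad\text{for }J=f,\qquad|\nu''\cdot J|^2\le\frac{2n_0(b_1-b_2)^2}{a+2b_2}\quad\text{for }J=J_{b_1}.$$
If $J$ is ample, then $|\nu''\cdot J'|$ is bounded as well, and only finitely many $\nu'$ occur. If $J=f$, then $m=\nu''\cdot f$ is bounded. So is $\varpi_i^M(\nu'\cdot J')$, unless $\alpha_i(m)=0$. In that case $\varpi_i^M(\nu'\cdot J')$ runs over a positive arithmetic progression, along which $q^{(\rho_M-\rho_L,\,\nu'\cdot K)}$ decays geometrically because $K\cdot f=-2$. So each coefficient on the right of~\eqref{wc} converges absolutely.

\emph{Step 3.} Suppose that $J=f$ and $b_2$ is large, or that $|b_1-b_2|$ is small. By Step 2 we then have $|\alpha(\nu'\cdot J)|<2$ for all roots $\alpha$ of $M$ in every nonzero term. By (F2), the bundles $(\mathfrak u_j)_{E_L}$ are sums of semistable bundles with slopes $\alpha(\nu'\cdot J)$. As $K\cdot J\le-2$, Serre duality shows that their second cohomology vanishes.

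Multiply~\eqref{point} by $\wt(E)/|\Aut E|$ and sum over $E$. Lemma~\ref{factor} and Proposition~\ref{C} give~\eqref{wc} for the pair $J,J'$, up to the order $n_0$.

\emph{Step 4.} By Lemma~\ref{gamma}b), relation~\eqref{wc} for the pairs $J,J'$ and $J',J''$ implies it for $J,J''$. The order of the error is preserved because $-\nu''^2\ge0$. We can pass from $f$ to any $J_b$ in finitely many steps of the kind allowed in Step 3. Since $n_0$ was arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formula}a).]
Substitute Proposition~\ref{fibre} into~\eqref{wc}, and write the degree as $ms+m'f$. Using $s\cdot K=a-2$, we get
\begin{equation}\label{cone}
Z_G^J(v)=Z_\circ\sum_LF_L\sum_{m,m'}\Gamma_L^G(m,m'+bm)\,\eps^{a(m,m)/2}q^{(a-2)(\rho^L,m)}\prod_{i\notin L}x_i^{-\varpi_i(m')}.
\end{equation}
Here $m$ is as in the statement, and the coordinates $\varpi_i(m')$, $i\notin L$, run independently over $\varpi_i(v'')+\ZZ$. The sum over each coordinate is a geometric series. It equals $x_i^{n_i}/(1-x_i)$ for either sign of $\alpha_i(m)$.
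\end{proof}

The exponent of $\eps$ in the $m$-th term of the resulting formula is $J^2(m,m)/2+O(|m|)$. So the sum converges to a meromorphic function, and the same argument applies to every $Z_M^J(\nu)$. The series~\eqref{cone} and its analogues for $M$ converge absolutely in the open set $\mathcal U$ where $\im\omega<0$ and $\tau_2/|\im\omega|$ is sufficiently large.

\section{Proof of Theorem~\ref{main}}

We first check that~\eqref{hat} converges. Twisting by central line bundles shows that, for each $L$, there are only finitely many different functions $\eps^{\nu^2/2}Z_L^J(\nu)$. Put $x=\nu\cdot J$. By Lemma~\ref{gamma}a), $\Gamma_L^G(x,x+Y)\ne0$ implies $|x|\le|Y|$. The expectation in~\eqref{hat} is therefore at most $\exp(-2\pi\tau_2|x|^2/J^2+O(|x|))$. On the other hand,
$$|\eps^{-\nu^2/2}|=\exp\left(\pi\tau_2|x|^2/J^2+\pi\tau_2\nu_\perp^2\right),$$
where the component $\nu_\perp$ orthogonal to $J$ lies in a negative definite space. So the series converges. The estimate survives small complex perturbations of the mean and the covariance. Hence $\widehat Z_G$ is real analytic outside the poles of the functions $Z_L^J$.

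Now let $X=\Sigma_a$ and $J=J_b$. Let $\Pi$ be the weight lattice of $R$, so that $\Pi\cap\fa_L$ has the basis $\varpi_i$, $i\notin L$. For $m,l\in\fa_L$ put
$$\zeta=m\tau+l,\qquad\xi=\zeta+2\omega\rho^L,$$
$$\Phi_L(m,l)=\frac{\exp\frac\pi{\tau_2}\left(4\omega^2|\rho^L|^2-\frac{J^2}2(\bar\zeta,\xi)+2\omega(\rho^L,\bar\zeta)-(J^2+2)\bar\omega(\rho^L,\xi)\right)}{\prod_{i\notin L}(-2\pi i)(\xi,\alpha_i^\vee)}.$$
The form is extended to $\fa\otimes\mathbb C$ bilinearly.

\begin{proposition}\label{lattice}
We have
$$\widehat Z_G(v)=Z_\circ\sum_LF_L\sum_{m\in\Lambda\cap\fa_L}\ \sum_{l\in\Pi\cap\fa_L}\psi_v(m,l)\,\Phi_L(m,l),$$
where $\psi_v(m,l)=\mathbf 1(m\equiv v')\,\ee\bigl((v'',l)-\tfrac a2(m,l)\bigr)$.
\end{proposition}
\begin{proof}
The right-hand side converges because of the factor $\exp(-\pi J^2(\bar\zeta,\zeta)/2\tau_2)$. Both sides are real analytic outside a locally finite union of complex hypersurfaces. So it suffices to work in $\mathcal U$.

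Substitute~\eqref{wc} into~\eqref{hat} and apply Lemma~\ref{gamma}b). The result is~\eqref{cone} with $\Gamma_L^G(m,m'+bm)$ replaced by $\EE\,\Gamma_L^G(m,m'+bm+Y)$. For fixed $m$, the part of the summand that depends on $m'\in\fa_L$ is
$$\EE\,\Gamma_L^G(m,m'+bm+Y)\,\ee\bigl(-(m',m\tau+2\omega\rho^L)\bigr).$$
This is the convolution of an exponentially decaying function with a Gaussian, so Poisson summation applies. Integrating in the coordinates $\varpi_i(m')$, we find that its Fourier transform at $l$ is
$$\frac{\ee(b(m,\xi))\,\EE\,\ee((Y,\xi))}{\prod_{i\notin L}(-2\pi i)(\xi,\alpha_i^\vee)}.$$
It enters the Poisson sum with the phase $\ee((v'',l))$. By the definition of $Y$,
$$\EE\,\ee((Y,\xi))=\exp\frac\pi{\tau_2}\Bigl((J^2+2)(\omega-\bar\omega)(\rho^L,\xi)-\frac{J^2}2(\xi,\xi)\Bigr).$$
The remaining exponentials combine as
$$\eps^{a(m,m)/2}q^{(a-2)(\rho^L,m)}\,\ee(b(m,\xi))=\ee\Bigl(\frac{J^2}2(m,\xi)-2\omega(\rho^L,m)-\frac a2(m,l)\Bigr).$$
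Substitute $m=(\zeta-\bar\zeta)/2i\tau_2$ in the first two terms on the right. The multiples of $\omega(\rho^L,\xi)$ cancel, and we obtain $\psi_v(m,l)\Phi_L(m,l)$.
\end{proof}

This proposition holds for non-split groups too. Let $G$ be split. We describe the data of $G^\dagger$ in the same space $\fa$. Its coweight lattice is $\Pi$, with the form $\ell(\cdot,\cdot)$. Its weight lattice is $\Lambda$, with the form $\ell^{-1}(\cdot,\cdot)$. A coweight $m^\dagger$ thus corresponds to the weight $\ell m^\dagger$, so that $\zeta^\dagger=\ell m^\dagger\tau+l^\dagger$. The coroots of $G^\dagger$ are the vectors $\alpha=\alpha^\vee/\ell_\alpha$, and
$$d_\alpha^\dagger=\ell_\alpha^\dagger=\ell/\ell_\alpha,\qquad\rho^\dagger=\ell\rho,\qquad h_\alpha^\dagger=\ell_\alpha^\dagger h_\alpha.$$

A prime will denote evaluation at $(\tau',\omega')=(-1/\ell\tau,\ \omega/\tau)$. Note that $\ell_\alpha\tau'=-1/(\ell_\alpha^\dagger\tau)$. We use the classical formulas
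$$\vartheta(x/\tau;-1/\tau)=\tau^{-1}\ee(x^2/2\tau)\,\vartheta(x;\tau),\qquad\eta(-1/\tau)=(\tau/i)^{1/2}\eta(\tau).$$
Since $\sum_{\alpha\in R_L^+}\ell_\alpha^\dagger h_\alpha=2\ell|\rho_L|^2$, they give
\begin{align}
Z_\circ'&=(-1)^r\prod_{i=1}^r(\ell_i^\dagger\tau)^{-1}\cdot\ee\Bigl(-\sum_i\frac{\ell_i^\dagger\omega^2}{2\tau}\Bigr)Z_\circ^\dagger,\label{t1}\\
F_L'&=\prod_{i\in L}(\ell_i^\dagger\tau)\cdot\ee\Bigl(-\frac{4\ell|\rho_L|^2\omega^2}\tau\Bigr)F_L^\dagger.\label{t2}
\end{align}

Next put $(m^\dagger,l^\dagger)=(l,-m)$. Then $\zeta'$, $\xi'$ and $\omega'\rho^L$ are obtained from their counterparts for $G^\dagger$ by dividing by $\ell\tau$. Also $\tau_2'=\tau_2/(\ell|\tau|^2)$. Each of the last three terms in the exponent of $\Phi_L$ pairs a holomorphic quantity with an antiholomorphic one, so it turns into the corresponding term for $G^\dagger$. For the first term we use $\omega'^2/\tau_2'=\ell(\omega^2/\tau_2-2i\omega^2/\tau)$. Therefore
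\begin{equation}\label{t3}
\Phi_L'(m,l)=\prod_{i\notin L}(\ell_i^\dagger\tau)\cdot\ee\Bigl(-\frac{4\ell|\rho^L|^2\omega^2}\tau\Bigr)\Phi_L^\dagger(l,-m).
\end{equation}
We have $|\rho_L|^2+|\rho^L|^2=|\rho|^2$ and $K^2=8$. So the factors in~\eqref{t1}--\eqref{t3} multiply to $(-1)^r\ee(-\iota\omega^2/\tau)$, whatever $L$ is.

It remains to compare the coefficients. For $v^\dagger=u's+u''f$ we have
$$v\cdot v^\dagger=-a(v',u')+(v'',u')+(v',u''),\qquad\psi_{v^\dagger}(l,-m)=\mathbf 1(l\equiv u')\,\ee\bigl(\tfrac a2(m,l)-(u'',m)\bigr).$$
Multiply the second expression by $\ee(v\cdot v^\dagger)$ and sum over $v^\dagger$. The sum over $u''$ forces $m\equiv v'$, and we get
$$\frac1{|\Omega|}\sum_{v^\dagger}\ee(v\cdot v^\dagger)\,\psi_{v^\dagger}(l,-m)=\psi_v(m,l).$$
With Proposition~\ref{lattice}, this proves the duality relation on $\Sigma_a$, including the case of $J_0$ on $\Sigma_1$. The shift $\tau\mapsto\tau+1$ does not change $Y$ or $F_L$. Its effect is therefore read off from~\eqref{cone}, in which all exponents $a(m,m)/2-(m,m')$ are congruent to $-v^2/2$ modulo 1.

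Finally, let $X=\PP^2$ and put $\mathsf b(\gamma)=\Theta_G(\gamma)/\prod_i\eta(\ell_i\tau)$. The vector $Y$ is the same for $\PP^2$ and for $(\Sigma_1,J_0)$. Also,
$$\sum_{\gamma'\mapsto\gamma}\Theta_L(\gamma')\,q^{-(\rho^L,\gamma')}=\Theta_G(\gamma).$$
By Theorem~\ref{formula}b), the completed function of $\Sigma_1$ with flux $v+\gamma s$ is therefore $\mathsf b(\gamma)$ times the completed function of $\PP^2$ with flux $v$. The lattice $Q^\vee$ has dual $\Pi$, and the square of its covolume is $|\Omega|\prod_i\ell_i$. So Poisson summation gives
$$\mathsf b'(\gamma)=|\Omega|^{-1/2}\,\ee\Bigl(\frac{\ell|\rho|^2\omega^2}{2\tau}\Bigr)\sum_{\gamma^\dagger}\ee\bigl(-(\gamma,\gamma^\dagger)\bigr)\,\mathsf b^\dagger(\gamma^\dagger).$$
Divide the duality relation for $\Sigma_1$ by this identity. Since $s^2=-1$, the sum over $\gamma^\dagger$ cancels. The value of $b_2$ drops from 2 to 1, and $K^2$ rises from 8 to 9. This is the required relation for $\PP^2$. The formula for $\tau\mapsto\tau+1$ follows by the same division. Theorem~\ref{main} is proved.

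\end{document}
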